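\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\Ab}{\mathbf{Ab}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title{The Sharp Kadison--Singer Bound for Strongly Rayleigh Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a homogeneous strongly Rayleigh measure with marginals at most $\eps_1$, whose elements carry isotropic vectors of squared norm at most $\eps_2$. Anari and Oveis Gharan showed that some set $S$ in its support has $\|\sum_{i\in S}v_iv_i^*\|\le 4(\eps_1+\eps_2)+2(\eps_1+\eps_2)^2$.

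We improve the bound to $(\sqrt{\eps_1}+\sqrt{\eps_2})^2$ and remove the assumptions of homogeneity, isotropy and rank one. For any strongly Rayleigh measure, and any positive semidefinite matrices of trace at most $\eps$ whose expected sum has norm at most $\delta$, some set in the support gives a sum of norm less than $(\sqrt\delta+\sqrt\eps)^2$. This is optimal for every $\delta$ and $\eps$. It follows from a single matrix inequality that also contains the theorem of Marcus, Spielman and Srivastava, constant included. The new ingredient is a Hodge--Riemann inequality that holds above the roots of a mixed characteristic polynomial. It yields a reversed Fischer inequality for determinants of differential operators.
\end{abstract}

\section{Introduction}

The solution of the Kadison--Singer problem by Marcus, Spielman and Srivastava rests on the following statement about independent random vectors.

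\begin{theorem}[\cite{MSS2}]\label{thm:mss}
Let $\eps>0$, and let $v_1,\dots,v_n$ be independent, finitely supported random vectors in $\C^d$ with $\sum_j\E v_jv_j^*=I$ and $\E\norm{v_j}^2\le\eps$ for all $j$. Then $\|\sum_j v_jv_j^*\|\le(1+\sqrt\eps)^2$ with positive probability.
\end{theorem}

Anari and Oveis Gharan found a version in which independence is replaced by negative dependence. For a probability measure $\mu$ on the subsets of $[m]$, put
$$g_\mu(w)=\sum_{S\subseteq[m]}\mu(S)\,w^S,\qquad w^S=\prod_{i\in S}w_i,\qquad p_i=\mathbb P_{S\sim\mu}[i\in S]=\partial_ig_\mu(\bone).$$
The numbers $p_i$ are the \emph{marginals} of $\mu$. The measure is \emph{homogeneous} if $g_\mu$ is, and \emph{strongly Rayleigh} if $g_\mu$ is real stable (Section~\ref{sec:stable}). Determinantal measures, and in particular random spanning trees, are strongly Rayleigh \cite{BBL}.

\begin{theorem}[\cite{AO}]\label{thm:ao}
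Let $\mu$ be homogeneous and strongly Rayleigh with $p_i\le\eps_1$ for all $i$. Let $v_1,\dots,v_m\in\R^d$ satisfy $\sum_iv_iv_i^*=I$ and $\norm{v_i}^2\le\eps_2$. Then some $S$ in the support of $\mu$ has
$$\Big\|\sum_{i\in S}v_iv_i^*\Big\|\le4(\eps_1+\eps_2)+2(\eps_1+\eps_2)^2.$$
\end{theorem}

Theorem~\ref{thm:ao} does not contain Theorem~\ref{thm:mss}, and it gives Weaver's $\mathrm{KS}_r$ \cite{Wea} only for $r\ge5$. Its authors asked whether the dependence on $\eps_1,\eps_2$ can be improved, and whether $\mathrm{KS}_2$ can be reached in this way. Ravichandran \cite{Rav} obtained the bound $\eps_2+4\eps_1^{1/4}$ for $\sqrt{\eps_1}+\sqrt{\eps_2}\le1$, which is better when $\eps_1$ is much smaller than $\eps_2$. Zhang and Zhang \cite{ZZ} extended Theorem~\ref{thm:ao} to hyperbolic polynomials, with the same constants. For independent choices more is known, including versions of higher rank \cite{Coh,Bra}, better partition bounds \cite{BCMS,RL}, and recently polynomial time algorithms \cite{EJ,JSS,Kat}. To our knowledge, the optimal constants for strongly Rayleigh measures have remained open.

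We show that negative dependence costs nothing.

\begin{theorem}[Main]\label{thm:main}
Let $\mu$ be a strongly Rayleigh measure on the subsets of $[m]$, let $\delta,\eps>0$, and let $A_1,\dots,A_m\in\C^{d\times d}$ be positive semidefinite with
$$\sum_{i=1}^mp_iA_i\preceq\delta I\qquad\text{and}\qquad\Tr A_i\le\eps\quad\text{for all }i.$$
Then
$$\mathbb P_{S\sim\mu}\bigg[\,\Big\|\sum_{i\in S}A_i\Big\|<\big(\sqrt\delta+\sqrt\eps\big)^2\bigg]>0.$$
In particular, Theorem~\ref{thm:ao} holds with the bound $(\sqrt{\eps_1}+\sqrt{\eps_2})^2$, and without homogeneity.
\end{theorem}

The bound cannot be lowered.

\begin{theorem}\label{thm:lower}
Let $\eta>0$.
\begin{enumerate}
\item[(a)] For every integer $k\ge2$ and every $0<\eps_2<1-1/k$, there is an instance of Theorem~\ref{thm:ao} with $\eps_1=1/k$ in which every $S$ in the support has
$$\Big\|\sum_{i\in S}v_iv_i^*\Big\|>\Big(\sqrt{\tfrac1k-\tfrac{\eps_2}{k-1}}+\sqrt{\eps_2}\Big)^2-\eta.$$
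\item[(b)] For all $\delta,\eps>0$, there is an instance of Theorem~\ref{thm:main}, with $\mu$ homogeneous and the $A_i$ real of rank one, in which every $S$ in the support has $\|\sum_{i\in S}A_i\|>(\sqrt\delta+\sqrt\eps)^2-\eta$.
\end{enumerate}
\end{theorem}

Thus Theorem~\ref{thm:main} is exactly optimal for all values of its parameters. Under the narrower hypotheses of Theorem~\ref{thm:ao}, with $\eps_1,\eps_2<1/2$, part (a) for $k=\lceil1/\eps_1\rceil$ places the best possible bound between
\begin{equation}\label{eq:window}
(1-\eps_1)(1-2\eps_2)\,(\sqrt{\eps_1}+\sqrt{\eps_2})^2\qquad\text{and}\qquad(\sqrt{\eps_1}+\sqrt{\eps_2})^2.
\end{equation}

We deduce Theorem~\ref{thm:main} from an inequality that assumes nothing about the size of the matrices.

\begin{theorem}\label{thm:master}
Let $\mu$ be strongly Rayleigh and let $B_1,\dots,B_m$ be positive semidefinite. Then some $S$ in the support of $\mu$ satisfies
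$$\sum_{i\in S}\frac{B_i}{1+\Tr B_i}\ \prec\ I+\sum_{i=1}^mp_iB_i.$$
\end{theorem}

This is a common strengthening of Theorems~\ref{thm:mss} and~\ref{thm:ao}. To recover Theorem~\ref{thm:mss}, put $\gamma=1/(\eps+\sqrt\eps)$. Create one element for each pair $(j,u)$, where $u$ is a value of $v_j$ with $\gamma\norm u^2<1$, and give it the matrix $B=\gamma uu^*/(1-\gamma\norm u^2)$. Then $B/(1+\Tr B)=\gamma uu^*$. Independently for each $j$, select one pair $(j,u)$ with probability proportional to $\mathbb P[v_j=u](1-\gamma\norm u^2)$. The normalizing constant is at least $1-\gamma\eps>0$, so $\sum p_iB_i\preceq\frac{\gamma}{1-\gamma\eps}I$. The generating polynomial is a product of linear forms with nonnegative coefficients, hence real stable. Theorem~\ref{thm:master} gives an outcome of norm less than $1/\gamma+1/(1-\gamma\eps)=(1+\sqrt\eps)^2$.

In particular, the strongly Rayleigh theorem now yields $\mathrm{KS}_r$ for every $r\ge2$, with the bound of \cite{MSS2}. This answers the question of \cite{AO}.

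\subsection{The Thin Basis Problem}

Given vectors spanning $\R^d$, the thin basis problem of \cite{AO} asks for a basis among them whose outer products have a sum of small norm. The \emph{base polytope} is the convex hull of the indicator vectors of the bases.

\begin{corollary}\label{cor:basis}
Let $v_1,\dots,v_m$ span $\R^d$, with $\norm{v_i}^2\le\eps$. If $x$ lies in the base polytope and $\sum_ix_iv_iv_i^*\preceq\delta I$, then some basis $T$ has $\|\sum_{i\in T}v_iv_i^*\|\le(\sqrt\delta+\sqrt\eps)^2$. In particular, if $\sum_iv_iv_i^*\preceq I$ and there are $k$ disjoint bases, then some basis has norm at most $(\sqrt\eps+1/\sqrt k)^2$.
\end{corollary}
\begin{proof}
Every point in the relative interior of the base polytope is the vector of marginals of a determinantal measure supported on bases \cite[Section 1.1]{AO}. Apply Theorem~\ref{thm:main} at a sequence of such points tending to $x$. Since there are finitely many bases, one of them satisfies the limiting bound. For the last claim, let $x$ be the average of the $k$ disjoint bases.
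\end{proof}

\subsection{Spectrally Thin Trees}

For an edge $e=\{a,b\}$ let $b_e=\bone_a-\bone_b$, and for an edge set $F$ let $L_F=\sum_{e\in F}b_eb_e^*$. A spanning tree $T$ of $G$ is \emph{$\alpha$-spectrally thin} if $L_T\preceq\alpha L_G$.

\begin{corollary}\label{cor:trees}
\begin{enumerate}
\item[(a)] A connected graph whose edges have effective resistance at most $\eps$ has a $4\eps$-spectrally thin spanning tree.
\item[(b)] Let $F$ be the edge set of a $k$-edge-connected graph, and let $W\succeq L_F$ be real symmetric with $b_e^*W^\dagger b_e\le\eps$ for all $e\in F$. Then some spanning tree $T\subseteq F$ has $L_T\preceq(\sqrt\eps+\sqrt{2/k})^2\,W$.
\end{enumerate}
\end{corollary}
\begin{proof}
In (a), let $F$ consist of all edges and put $W=L_G$. In both parts the vectors $v_e=W^{\dagger/2}b_e$ satisfy $\sum_{e\in F}v_ev_e^*\preceq I$ and $\norm{v_e}^2\le\eps$, and the bases of their span are the spanning trees. For (a), apply Corollary~\ref{cor:basis} to the marginals of the uniform spanning tree, which are the effective resistances. For (b), double every edge. The resulting graph has $k$ disjoint spanning trees \cite{NW}, and their average is a point of the base polytope with $x_e\le2/k$.
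\end{proof}

Harvey and Olver \cite{HO} proved (a) with $O(\eps)$, and Theorem~\ref{thm:ao} gives $8\eps+8\eps^2$. Part (b) sharpens the bound $O(\eps+1/k)$ that \cite{AO} proved for use in the Asymmetric Traveling Salesman Problem. Trees that are thin only with respect to cuts are a separate matter; a recent preprint \cite{OAI} announces a proof of the strong thin tree conjecture.

\subsection{Proof Overview}

We use interlacing families as in \cite{MSS1,MSS2,AO}; what changes is the root bound. We write the expected characteristic polynomial as
$$P(Z,w)=\det(N)\,g_\mu(w),\qquad N=Z-\sum_iB_i\,\partial_{w_i}.$$
If $N$ is diagonal, then $\det N$ is a product of first order operators, and the barrier argument of \cite{MSS2} applies to it factor by factor and gives the desired bound. The difficulty lies in the off-diagonal entries.

We show that, in a suitable basis, they can only help. If $v$ is a unit eigenvector of the matrix $\adj(N)g_\mu$ evaluated at the point under consideration, and $H=v^\perp$, then under a natural hypothesis
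$$\det(N)\,g_\mu\ \ge\ (v^*Nv)\det(N_H)\,g_\mu$$
at that point, where $N_H$ is the compression to $H$. This is Fischer's inequality with the direction reversed. It lets us split off one first order factor at a time.

The difference of the two sides is the value of a Hermitian form, whose sign is given by a Hodge--Riemann inequality. Following Timorin's proof of the mixed Hodge--Riemann relations \cite{Tim}, we restrict a null vector of the form to hyperplanes and use induction on the dimension. The classical argument ends with an Euler identity in which all terms have the same sign. Here the terms have both signs. We overcome this by comparing the identity with the corresponding one for $P$, at a counterexample that maximizes $P/(1+\Tr Z)^d$.

\section{Preliminaries}

Throughout, $V$ is a complex inner product space of dimension $d$, and $\Herm(V)$ is the real space of Hermitian operators on it. The compression of $Z$ to a subspace $H$ is $Z_H$. We write $\partial_c$ for the derivative in direction $c$, and $\partial_i$ for $\partial_{w_i}$.

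\subsection{Interlacing Families}

Let $\mathcal F$ be a nonempty family of subsets of $[m]$, and let $q_S$, $S\in\mathcal F$, be real univariate polynomials of a common positive degree with positive leading coefficients. For $s\in\{0,1\}^k$, let $q_s$ be the sum of the $q_S$ over the sets whose indicator vector begins with $s$. The next lemma combines the method of \cite{MSS1} with the standard criterion for a common interlacing; see \cite[Section 2.1]{AO}.

\begin{lemma}\label{lem:interlace}
Suppose that $q_{s0}+\lambda q_{s1}$ is real-rooted or zero for all $0\le k<m$, $s\in\{0,1\}^k$ and $\lambda>0$. Then some $q_S$ has its largest root at most the largest root of $\sum_{S\in\mathcal F}q_S$.
\end{lemma}

\subsection{Stable Polynomials}\label{sec:stable}

We consider polynomials on $\Herm(V)\times\R^m$, where either factor may be absent. Let $K$ be the cone of pairs $(Z,w)$ with $Z\succeq0$ and $w\ge0$. A polynomial $p$ is \emph{stable} if $p(x+\sqrt{-1}\,y)\ne0$ for all real $x$ and all $y\in\inter K$. It is \emph{real stable} if it is also real.

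The following operations turn a real stable polynomial into one that is real stable or zero: setting a variable $w_i$ to a real number, differentiating in $w_i$, multiplying by $w_i$, rescaling $w_i$ by a positive factor, and restricting to a real line with direction in $K$. In one variable, real stable means real-rooted. See \cite{Wag} for these facts. We also use the theorem of Lieb and Sokal \cite{LS,Wag}.

\begin{lemma}\label{lem:LS}
If $f,g\in\C[w_1,\dots,w_m]$ are stable, then $f(-\partial_1,\dots,-\partial_m)\,g$ is stable or zero.
\end{lemma}

As in \cite{MSS2}, define the set of points \emph{above the roots} of $p$ and the \emph{barrier functions} by
$$\Ab_p=\{x:\ p(x+t)>0\text{ for all }t\in K\},\qquad\Phi_p^c=\partial_cp/p,\qquad\Phi^i_p=\partial_ip/p.$$

\begin{lemma}\label{lem:Ab}
Let $p$ be real stable and let $c_0\in\inter K$.
\begin{enumerate}
\item[(a)] The top-degree part of $p$ is nonzero at $c_0$. A point $x$ lies in $\Ab_p$ if and only if $p(x+sc_0)>0$ for all $s\ge0$. If $\Ab_p$ is nonempty, then it is an open convex connected component of $\{p\neq0\}$, and $\log p$ is concave on it.
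\item[(b)] For $c\in K$, the function $\Phi^c_p$ on $\Ab_p$ is nonnegative, convex, and nonincreasing in every direction of $K$. It is positive unless $\partial_cp\equiv0$.
\end{enumerate}
\end{lemma}
\begin{proof}
These are standard facts on hyperbolic polynomials; we recall the reduction. We may assume $n=\deg p\ge1$. The top-degree part is stable by Hurwitz's theorem, so it has no zero in $\inter K$. Hence $\hat p(x,x_0)=x_0^np(x/x_0)$ is hyperbolic with respect to $(c_0,0)$, and its open hyperbolicity cone $\Gamma$ contains $\inter K\times\{0\}$. By G{\aa}rding \cite{Gar}, $\Gamma$ is a convex component of $\{\hat p\ne0\}$, it consists of the points $y$ with $\hat p(y+s(c_0,0))\ne0$ for all $s\ge0$, and $\log|\hat p|$ is concave on it. Since $\Gamma+\overline\Gamma\subseteq\Gamma$, the set $\Ab_p$ is the slice $x_0=1$ of $\Gamma$ if $\hat p>0$ on $\Gamma$, and is empty otherwise. This gives (a).

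For $c\in\inter K$, the function $1/\Phi^c_p$ is positive and concave on $\Ab_p$ \cite[Corollary 4.6]{BGLS}. A positive concave function on a ray is nondecreasing. So the first sentence of (b) holds for such $c$, and by continuity for all $c\in K$. Finally, if $\Phi_p^c(x)=0$, then $\partial_cp$ vanishes on $x+K$, hence identically.
\end{proof}

The next lemma is the barrier step of \cite{MSS2}.

\begin{lemma}\label{lem:shift}
Let $g\in\R[w_1,\dots,w_m]$ be real stable, $b\in\Ab_g$, $c\in\R^m_{\geq 0}$ and $\zeta\ge1+\Phi^c_g(b)$. Then $h=(\zeta-\partial_c)g$ is real stable, $b+c\in\Ab_h$, and $\Phi^i_h(b+c)\le\Phi^i_g(b)$ for all $i$.
\end{lemma}
\begin{proof}
We have $h=g\cdot(\zeta-\Phi^c_g)$, and the second factor is at least $1$ on $b+K$. So $b+c\in\Ab_h$, and $h$ is real stable by Lemma~\ref{lem:LS}. Since $\partial_i\Phi^c_g=\partial_c\Phi^i_g\le0$, at the point $b+c$ we have
$$\Phi^i_h=\Phi^i_g-\frac{\partial_c\Phi^i_g}{\zeta-\Phi^c_g}\le\Phi^i_g-\partial_c\Phi^i_g.$$
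By convexity, the right side is at most $\Phi^i_g(b)$.
\end{proof}

To treat matrices of higher rank we use an observation of Cohen \cite{Coh} and Br\"and\'en \cite{Bra}, in the following form.

\begin{lemma}\label{lem:unshift}
Let $p$ be real stable with $\Ab_p\ne\emptyset$, and let $c\in K$. If $x\in\Ab_{p-\partial_cp}$, then $x-c\in\Ab_p$.
\end{lemma}
\begin{proof}
For $c_0\in\inter K$, the ray $x+sc_0$, $s\geq0$, eventually lies in $\Ab_p$. It cannot meet the boundary of $\Ab_p$, where $p=0$ and $\partial_cp\ge0$. So $x\in\Ab_p$ and $\Phi^c_p(x)<1$. The roots $-\lambda_j$ of $s\mapsto p(x+sc)$ are real and negative, and $\sum_j1/\lambda_j=\Phi_p^c(x)<1$. Hence every $\lambda_j$ exceeds $1$, and $p$ has no zero on the segment from $x$ to $x-c$.
\end{proof}

\subsection{Facts from Linear Algebra}

Let $\Lambda=\bigoplus\Lambda^{p,q}$ be the exterior algebra of $V\oplus\overline V$, with its usual conjugation, so that $\Lambda^{1,0}=V$. Given an orthonormal basis $e_1,\dots,e_d$ and a matrix $N$, put
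$$\omega_N=\sqrt{-1}\sum_{a,b}N_{ab}\,e_a\wedge\bar e_b,\qquad\text{so that}\qquad\omega_{xy^*}=\sqrt{-1}\,x\wedge\bar y.$$
These elements commute with all of $\Lambda$, and $\omega_N$ is real if $N$ is Hermitian. Write $\omega_a=\omega_{e_ae_a^*}$, and let $\int\theta$ be the coefficient of $\omega_1\wedge\dots\wedge\omega_d$ in $\theta\in\Lambda$. Expanding the exponential gives
\begin{equation}\label{eq:det}
\int e^{\omega_N}=\det N,\qquad\int\sqrt{-1}\,x\wedge\bar y\wedge e^{\omega_N}=y^*\adj(N)\,x.
\end{equation}
Let $v$ be a unit vector and $H=v^\perp$. The orthogonal projection $\Pi_H$ induces a homomorphism $\theta\mapsto\theta_H$ onto the corresponding algebra of $H$. It sends $\omega_N$ to $\omega_{N_H}$, and
\begin{equation}\label{eq:restrict}
\int\omega_{vv^*}\wedge\theta=\int_H\theta_H.
\end{equation}
If $d\ge2$, $N$ is Hermitian and $\xi=\Pi_HNv$, then cofactor expansion gives
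\begin{equation}\label{eq:block}
\det N=(v^*Nv)\det N_H-\xi^*\adj(N_H)\,\xi,\qquad\Pi_H\adj(N)v=-\adj(N_H)\,\xi.
\end{equation}
All of these are polynomial identities. They remain valid when the entries are polynomials in $\partial_1,\dots,\partial_m$, which conjugation treats as real variables.

\section{The Mixed Characteristic Polynomial}

Let $g\in\R[w_1,\dots,w_m]$ be real stable, and let $B_1,\dots,B_m\succeq0$ act on $V$. Define
$$N=Z-\sum_{i=1}^mB_i\partial_i,\qquad P(Z,w)=\det(N)\,g(w),\qquad M(Z,w)=\adj(N)\,g(w).$$
We write $P[g]$ when $g$ must be shown. For a subspace $H$, the polynomial $P_H$ is defined in the same way from the compressions $(B_i)_H$, with $P_{\{0\}}=g$. For a unit vector $v$,
\begin{equation}\label{eq:minor}
\partial_{vv^*}P=v^*Mv=P_{v^\perp}.
\end{equation}
Taylor's formula shows that
\begin{equation}\label{eq:leaf}
P[w^S](Z,w)=\prod_{i\in S}(w_i-\partial_{B_i})\det Z.
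\end{equation}
So for matrices of rank one, $P[g_\mu](xI,\bone)=\E\det(xI-\sum_{i\in S}B_i)$. Up to a change of variable, this is the mixed characteristic polynomial of \cite{AO}.

\begin{lemma}\label{lem:P}
The polynomial $P$ is real stable. Moreover:
\begin{enumerate}
\item[(a)] If $(Z,w)\in\Ab_P$, then $(Z_H,w)\in\Ab_{P_H}$ for every subspace $H$. In particular, $w\in\Ab_g$, $M(Z,w)\succ0$ and $Z\succ0$.
\item[(b)] If $w\in\Ab_g$ and $P(Z+sI,w)>0$ for all $s\ge0$, then $(Z,w)\in\Ab_P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $Z$ with positive definite imaginary part. Then $f(y)=\det(Z+\sum_iy_iB_i)$ is stable, and $P(Z,\cdot)=f(-\partial)g$. This polynomial is nonzero, since its top-degree part is $\det Z$ times that of $g$. By Lemma~\ref{lem:LS} it is stable. Hence $P$ is real stable.

(a) The polynomial $P_{v^\perp}$ is nonzero, so it is positive on $\Ab_P$ by \eqref{eq:minor} and Lemma~\ref{lem:Ab}(b). This proves that $M\succ0$ and settles the case of hyperplanes. The general case follows by iteration. For a line $H=\C v$ we get $(v^*Zv)g>\sum_i(v^*B_iv)\partial_ig\ge0$, so $Z\succ0$.

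(b) On the ray $w+t\bone$, $t\ge0$, the polynomial $g$ is positive and has full degree. So every ratio $\partial^\alpha g/g$ is bounded there. Thus $P(Z+(s+t)I,w+t\bone)/g(w+t\bone)$ is a monic polynomial in $s+t$ whose coefficients are bounded uniformly in $t$. For large $s$ it is positive for all $t\ge0$, so $(Z+sI,w)\in\Ab_P$. As $P$ has no zero on the segment from this point to $(Z,w)$, Lemma~\ref{lem:Ab}(a) gives the claim.
\end{proof}

The next theorem passes from the polynomial to a set in the support. Its interlacing step is that of \cite[Section 3]{AO}.

\begin{theorem}\label{thm:round}
Let $\mu$ be strongly Rayleigh, and suppose that $(Z,w)\in\Ab_{P[g_\mu]}$ with all $w_i>0$. Then some $S$ in the support of $\mu$ has $\sum_{i\in S}B_i/w_i\prec Z$.
\end{theorem}
\begin{proof}
For $S$ in the support, put $q_S(x)=\mu(S)\,P[w^S](Z+xI,w)$. It has degree $d$ and a positive leading coefficient. For $s\in\{0,1\}^k$, let $g_s$ be the part of $g_\mu$ coming from the sets whose indicator vector begins with $s$. We have $g_{s0}=g_s|_{w_{k+1}=0}$ and $g_{s1}=w_{k+1}\partial_{k+1}g_s$, and $g_{s0}+\lambda g_{s1}$ is $g_s$ with one variable rescaled. So all these polynomials are real stable or zero. Since $P[g]$ is linear in $g$, Lemma~\ref{lem:P} shows that Lemma~\ref{lem:interlace} applies. The sum of the $q_S$ is $P[g_\mu](Z+xI,w)$, whose roots are negative. Hence some $q_S$ is positive on $[0,\infty)$.

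For $T\subseteq S$, let $f_T=\prod_{i\in T}(1-\partial_{B_i/w_i})\det$, a polynomial on $\Herm(V)$. By \eqref{eq:leaf} and Lemma~\ref{lem:P} it is real stable, and $\Ab_{f_T}\ne\emptyset$ because its top-degree part is $\det$. By Lemma~\ref{lem:Ab}(a), $Z\in\Ab_{f_S}$. Removing the factors one at a time with Lemma~\ref{lem:unshift} gives $Z-\sum_{i\in S}B_i/w_i\in\Ab_{\det}$, which is the positive definite cone.
\end{proof}

\section{A Hodge--Riemann Inequality above the Roots}

We keep the notation of the previous section, with $d\ge1$. Our aim is the reversed Fischer inequality.

\begin{theorem}\label{thm:fischer}
Let $v$ be a unit eigenvector of $M(Z,w)$, and let $H=v^\perp$. If $(Z_H,w)\in\Ab_{P_H}$, then at the point $(Z,w)$,
$$\det(N)\,g\ \ge\ (v^*Nv)\det(N_H)\,g.$$
\end{theorem}

It follows from a signature theorem for the following form.

\begin{definition}
Let $\cT$ be the space of expressions
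$$\Psi=\xi_0+\chi+\sum_{i=1}^m\xi_i\partial_i,\qquad\xi_0,\dots,\xi_m\in V,\quad\chi\in\Lambda^{2,1}.$$
Let $\cT_0=V\oplus\Lambda^{2,1}$, and let $|\Psi|^2=\sum_{i\ge1}\norm{\xi_i}^2$, a seminorm with kernel $\cT_0$. At each point $(Z,w)$, define a Hermitian form on $\cT$ by
$$Q(\Psi,\Psi')=\Big(\int\sqrt{-1}\,\Psi\wedge\overline{\Psi'}\wedge e^{\omega_N}\Big)g(w),\qquad Q(\Psi)=Q(\Psi,\Psi).$$
We call $\Psi$ \emph{primitive} at $(Z,w)$ if $Q(\Psi,x)=0$ for all $x\in V$.
\end{definition}

By \eqref{eq:det}, $Q(x)=x^*Mx$ for $x\in V$. So $Q$ is positive definite on $V$ at every point of $\Ab_P$. Derivatives of $Q(\Psi)$ in $Z$ or $w$ are always taken with $\Psi$ held fixed. The form attached to a subspace $H$ is denoted by $Q_H$.

\begin{theorem}\label{thm:HR}
If $(Z,w)\in\Ab_P$ and $\Psi$ is primitive at $(Z,w)$, then $Q(\Psi)\le0$. The inequality is strict if $0\ne\Psi\in\cT_0$.
\end{theorem}

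For matrices $B_i=0$ this combines the classical Hodge--Riemann relations in bidegree $(2,1)$ with the log-concavity of $g$. Other extensions of the classical relations, to homogeneous polynomials in positive forms, can be found in \cite{RSW} and its references. We first show how Theorem~\ref{thm:HR} is used.

\begin{proof}[Proof of Theorem~\ref{thm:fischer}]
For $d=1$ the two sides are equal. For $d\ge2$, let $\Psi=\Pi_HNv$. This is an element of the space $\cT$ of $H$, with $\chi=0$. By \eqref{eq:det} and \eqref{eq:block}, every $x\in H$ satisfies
$$Q_H(\Psi,x)=x^*\adj(N_H)\Psi\,g=-x^*Mv=0.$$
So $\Psi$ is primitive. By \eqref{eq:block} and Theorem~\ref{thm:HR}, the difference of the two sides is $-Q_H(\Psi)\ge0$.
\end{proof}

We prove Theorem~\ref{thm:HR} by induction on $d$, simultaneously for all $m$, $g$ and $B_i$. The component $\chi$ was not needed above. It is included so that null vectors restrict to primitive vectors on hyperplanes.

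We begin with two identities. Let $\Psi^R$ be obtained from $\Psi$ by replacing $\chi$ with $R\chi$, where $R>0$. The automorphism of $\Lambda$ that multiplies $\Lambda^{p,q}$ by $R^{(p+q)/2}$ multiplies $\int$ by $R^d$ and sends $\Psi$ to $R^{1/2}\Psi^R$. Hence, showing the matrices as subscripts,
\begin{equation}\label{eq:scale}
Q_{Z,B}(\Psi^R)=R^{d-1}\,Q_{Z/R,\,B/R}(\Psi).
\end{equation}
For fixed $\Psi$, define the Hermitian matrix $D=D(Z,w)$ by $\partial_XQ(\Psi)=-\Tr(XD)$ for all $X\in\Herm(V)$. By \eqref{eq:restrict}, for a unit vector $v$ and $H=v^\perp$,
\begin{equation}\label{eq:D}
v^*Dv=-Q_H(\Psi_H).
\end{equation}
Differentiate \eqref{eq:scale} at $R=1$, and do the same with the identity $P_{Z,B}=R^dP_{Z/R,B/R}$. This gives the Euler identities
\begin{align}
(d-1)\,Q(\Psi)-2\operatorname{Re}Q(\Psi,\chi)&=-\Tr(ZD)+\sum_i\Tr(B_i\,\partial_iD),\label{eq:eulerQ}\\
d\cdot P&=\Tr(ZM)-\sum_i\Tr(B_i\,\partial_iM).\label{eq:eulerP}
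\end{align}

The first lemma will describe the form for large $Z$.

\begin{lemma}\label{lem:free}
Suppose that all $B_i$ are zero, $Z\succ0$, $w\in\Ab_g$ and $\eta>0$. Then the form $Q-\eta|\cdot|^2$ has $d$ positive eigenvalues, and all its other eigenvalues are negative.
\end{lemma}
\begin{proof}
A linear change of coordinates lets us take $Z=I$. It multiplies $Q$ by a positive constant and replaces $|\cdot|$ with another Hilbert seminorm whose kernel is $\cT_0$. Consider the following elements:
$$e_a;\qquad e_a\wedge(\omega_b-1)\quad(a\ne b);\qquad e_a\wedge\omega_{e_be_c^*}\quad(a<b,\ c\notin\{a,b\}).$$
They form a basis of $\cT_0$. The integral of $e^{\omega_I}$ times a product of distinct $\omega_a$ is $1$, and it vanishes for all monomials not proportional to such a product. Also $\omega_b\wedge\omega_b=0$ and $\omega_{e_be_c^*}\wedge\omega_{e_ce_b^*}=-\omega_b\wedge\omega_c$. It follows that the basis is $Q$-orthogonal, that $Q(e_a)=g(w)$, and that $Q=-g(w)$ on the other basis elements.

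The elements $\Psi=\sum_{i\geq1}\xi_i(\partial_i-\Phi^i_g(w))$ form a complement of $\cT_0$ that is orthogonal to $\cT_0$. On this complement $|\cdot|$ is a norm, and
$$Q(\Psi)=g(w)\sum_{i,j}(\partial_i\partial_j\log g)(w)\,\xi_j^*\xi_i\le0,$$
because $\log g$ is concave.
\end{proof}

The second lemma shows that Theorem~\ref{thm:HR} implies a bound on its own derivative.

\begin{lemma}\label{lem:derivative}
Assume Theorem~\ref{thm:HR} in dimension $d$. If $(Z,w)\in\Ab_P$ and $\Psi$ is primitive at $(Z,w)$, then at that point $\partial_iQ(\Psi)\ge\Phi^i_P\cdot Q(\Psi)$ for every $i$.
\end{lemma}
\begin{proof}
Add a variable $z$, with associated matrix $0$, and put $\tilde g=(z-\partial_i)g$. This polynomial is real stable, by the case $d=1$ of Lemma~\ref{lem:P}. The corresponding polynomial is $\tilde P=P\cdot(z-\Phi^i_P)$. Fix $z>\Phi^i_P(Z,w)$. By Lemma~\ref{lem:Ab}(b), $(Z,w,z)\in\Ab_{\tilde P}$. For $\Psi,\Psi'\in\cT$ and $\xi,\xi'\in V$, the corresponding form is
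$$\tilde Q(\Psi+\xi\partial_z,\ \Psi'+\xi'\partial_z)=(z-\partial_i)Q(\Psi,\Psi')+Q(\xi,\Psi')+Q(\Psi,\xi').$$
Since $Q$ is definite on $V$, we can choose $\xi$ so that $Q(\xi,x)=-(z-\partial_i)Q(\Psi,x)$ for all $x\in V$. Then $\Psi+\xi\partial_z$ is primitive for $\tilde Q$. Moreover $Q(\Psi,\xi)=0$, as $\Psi$ is primitive for $Q$. Theorem~\ref{thm:HR} therefore gives
$$0\ge\tilde Q(\Psi+\xi\partial_z)=(z-\partial_i)Q(\Psi).$$
Now let $z$ decrease to $\Phi^i_P(Z,w)$.
\end{proof}

The third lemma compares the two Euler identities.

\begin{lemma}\label{lem:direction}
Let $d\ge2$, assume Theorem~\ref{thm:HR} in dimension $d-1$, and let $(Z,w)\in\Ab_P$. There is a Hermitian matrix $X\preceq Z$ such that, at this point, $\partial_XP=d\cdot P$ and every $\Psi\in\cT$ that is $Q$-orthogonal to $\cT_0$ satisfies:
\begin{enumerate}
\item[(a)] $\partial_XQ(\Psi)\ge(d-1)\,Q(\Psi)$;
\item[(b)] $\partial_IQ(\Psi)\le0$, with strict inequality if $0\ne\Psi\in\cT_0$.
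\end{enumerate}
\end{lemma}
\begin{proof}
Write $B_i=\sum_j\beta_{ij}v_{ij}v_{ij}^*$ with $\beta_{ij}\ge0$ and unit vectors $v_{ij}$. Let $\phi_{ij}\ge0$ be the value of $\Phi^i_{P_H}$ at $(Z_H,w)$ for $H=v_{ij}^\perp$. Put
$$Y=\sum_{i,j}\beta_{ij}\phi_{ij}\,v_{ij}v_{ij}^*\succeq0,\qquad X=Z-Y.$$
By \eqref{eq:minor}, $\sum_i\Tr(B_i\partial_iM)=\Tr(YM)$. So \eqref{eq:eulerP} reads $d\cdot P=\Tr(XM)=\partial_XP$.

Let $\Psi$ be orthogonal to $\cT_0$, let $v$ be a unit vector, and let $H=v^\perp$. For $x\in H$, \eqref{eq:restrict} gives
$$Q_H(\Psi_H,x)=Q(\Psi,\omega_{vv^*}\wedge x)=0.$$
Thus $\Psi_H$ is primitive at $(Z_H,w)$, and this point lies in $\Ab_{P_H}$ by Lemma~\ref{lem:P}. By \eqref{eq:D}, the inductive hypothesis and Lemma~\ref{lem:derivative},
$$v^*Dv\ge0,\qquad v^*(\partial_iD)v\le\Phi^i_{P_H}\cdot v^*Dv.$$
Taking $v=v_{ij}$ and summing, we get $\sum_i\Tr(B_i\partial_iD)\le\Tr(YD)$. As $Q(\Psi,\chi)=0$, identity \eqref{eq:eulerQ} yields $(d-1)Q(\Psi)\le-\Tr(XD)=\partial_XQ(\Psi)$. This is (a).

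Since $D\succeq0$, we have $\partial_IQ(\Psi)=-\Tr D\le0$. Suppose now that $\Psi=\xi_0+\chi\in\cT_0$ and $D=0$. We must show that $\Psi=0$.

If $d=2$, then $0=Q(\Psi,\chi')=g(w)\int\sqrt{-1}\,\xi_0\wedge\overline{\chi'}$ for all $\chi'\in\Lambda^{2,1}$, so $\xi_0=0$. Then $0=Q(\chi,x)=g(w)\int\sqrt{-1}\,\chi\wedge\bar x$ for all $x\in V$, so $\chi=0$.

If $d\ge3$, the strict part of the inductive hypothesis gives $\Psi_H=0$ for every hyperplane $H$. In particular $\xi_0=0$. Use the inner product to view $\chi$ as a function $\chi(x,y;z)$ on $V^3$, antilinear in $x,y$ and linear in $z$. Any two vectors lie in a common hyperplane, so $\chi(x,y;x)=0$ for all $x,y$. Polarizing in $x$ gives $\chi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HR}]
Let $d=1$. Then $\Lambda^{2,1}=0$, and a primitive element has the form $\sum_ic_i(\partial_i-\Phi_g^i(w))e_1$. On it, $Q=g\sum_{i,j}c_i\bar c_j\partial_i\partial_j\log g\le0$. No nonzero element of $\cT_0=V$ is primitive.

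Let $d\ge2$ and assume the theorem in dimension $d-1$. Fix $w$ and $\eta>0$, and let $\Omega=\{Z:(Z,w)\in\Ab_P\}$. This is an open set of positive definite matrices. We may assume that it is nonempty, so $w\in\Ab_g$. Define
$$R(Z)=1+\Tr Z,\qquad Q^\eta=Q-\eta R(Z)^{d-1}|\cdot|^2,\qquad F(Z)=\frac{P(Z,w)}{R(Z)^d}.$$
Call $Z\in\Omega$ \emph{bad} if $Q^\eta$ has at least $d+1$ nonnegative eigenvalues at $Z$. The bad set is closed in $\Omega$. We show that it is empty. Suppose it is not.

\smallskip
\emph{Step 1: $F$ attains a maximum on the bad set.} The function $F$ is positive and bounded on $\Omega$. Let $Z_n$ be a maximizing sequence of bad points. Suppose that $R_n=R(Z_n)\to\infty$ along a subsequence. We may assume that $Z_n/R_n\to Z_\infty\succeq0$. Then $F(Z_n)\to g(w)\det Z_\infty$, so $Z_\infty\succ0$. By \eqref{eq:scale}, the form $Q^\eta$ at $Z_n$ has the same signature as $Q_{Z_n/R_n,\,B/R_n}-\eta|\cdot|^2$. These forms converge to $Q_{Z_\infty,0}-\eta|\cdot|^2$, which therefore has at least $d+1$ nonnegative eigenvalues. This contradicts Lemma~\ref{lem:free}.

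Hence the sequence is bounded, and has a limit point $Z$. There $P(Z,w)>0$, so $Z\in\Omega$ by Lemma~\ref{lem:Ab}(a). Thus $Z$ is a bad point at which $F$ is largest.

\smallskip
\emph{Step 2: some nearby bad point has a larger value of $F$.} Take $X$ from Lemma~\ref{lem:direction} at $(Z,w)$. Since $\partial_XR=\Tr X\le\Tr Z<R$, we have
$$\partial_X\log F=d-d\,\frac{\Tr X}{R}>0.$$
Fix $\kappa>0$ so small that $F$ also has a positive derivative in the direction $X'=X-\kappa I$.

Let $\Psi\ne0$ lie in the kernel of $Q^\eta$ at $Z$. Since $|\cdot|$ vanishes on $\cT_0$, the element $\Psi$ is $Q$-orthogonal to $\cT_0$. By Lemma~\ref{lem:direction}(a) and the inequality $\partial_XR<R$,
$$\partial_XQ^\eta(\Psi)\ge(d-1)Q(\Psi)-(d-1)\eta R^{d-1}|\Psi|^2=(d-1)Q^\eta(\Psi)=0.$$
Also
$$\partial_IQ^\eta(\Psi)=\partial_IQ(\Psi)-d(d-1)\eta R^{d-2}|\Psi|^2<0.$$
Indeed, both terms are nonpositive. The second is negative if $\Psi\notin\cT_0$, and the first is negative if $\Psi\in\cT_0$, by Lemma~\ref{lem:direction}(b). Therefore the form $\dot Q=\partial_{X'}Q^\eta$ is positive definite on the kernel of $Q^\eta$.

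Let $U\subseteq\cT$ be spanned by the eigenvectors of $Q^\eta$ at $Z$ with nonnegative eigenvalues, so $\dim U\ge d+1$. On $U$, the form $Q^\eta$ is semidefinite and $\dot Q$ is positive definite on its kernel. So $\dot Q+\lambda Q^\eta$ is positive definite on $U$ for some $\lambda>0$. For $0<s\le1/\lambda$, the form at $Z+sX'$, restricted to $U$, is
$$Q^\eta+s\dot Q+O(s^2)\succeq s(\dot Q+\lambda Q^\eta)+O(s^2),$$
which is positive definite when $s$ is small. So for small $s>0$, the point $Z+sX'$ is bad and has a larger value of $F$. This contradicts Step 1.

\smallskip
\emph{Conclusion.} There are no bad points. Let $Z\in\Omega$, and let $\Psi\ne0$ be primitive. The form $Q^\eta$ is positive definite on $V$, and $\Psi$ is $Q^\eta$-orthogonal to $V$. If $Q^\eta(\Psi)\ge0$, then $Q^\eta$ is semidefinite on the $(d+1)$-dimensional space $V\oplus\C\Psi$, and $Z$ is bad. Hence $Q(\Psi)<\eta R^{d-1}|\Psi|^2$. For $\Psi\in\cT_0$ this is the strict inequality. In general, let $\eta\to0$.
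\end{proof}

\section{The Multivariate Barrier Argument}

With Theorem~\ref{thm:fischer} available, the barrier argument can proceed one dimension at a time.

\begin{theorem}\label{thm:barrier}
Let $g$ be real stable, $b\in\Ab_g$, and $B_1,\dots,B_m\succeq0$. Suppose that
$$w_i=b_i+\Tr B_i\quad\text{for all }i,\qquad Z\succeq I+\sum_{i=1}^m\Phi^i_g(b)\,B_i.$$
Then $(Z,w)\in\Ab_P$.
\end{theorem}
\begin{proof}
We use induction on $d$, for all $g$ and $b$. For $d=0$, the statement is the hypothesis $b\in\Ab_g$. Let $d\ge1$. We have $w\in\Ab_g$, and the hypothesis on $Z$ is preserved by adding $sI$ with $s\ge0$. By Lemma~\ref{lem:P}(b), it suffices to show that $P(Z,w)>0$.

Let $v$ be a unit eigenvector of $M(Z,w)$. Put $H=v^\perp$, $c_i=v^*B_iv$ and $\zeta=v^*Zv$. Then $v^*Nv=\zeta-\partial_c$, and
$$\zeta\ge1+\Phi^c_g(b),\qquad Z_H\succeq I_H+\sum_i\Phi^i_g(b)(B_i)_H,\qquad w_i=b_i+c_i+\Tr(B_i)_H.$$
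The inductive hypothesis for $g$ and $b$ on $H$ gives $(Z_H,w-c)\in\Ab_{P_H}$. Hence $(Z_H,w)\in\Ab_{P_H}$, and Theorem~\ref{thm:fischer} applies:
$$P(Z,w)\ge\big(\det(N_H)\,h\big)(Z_H,w),\qquad\text{where }h=(\zeta-\partial_c)g.$$
By Lemma~\ref{lem:shift}, $h$ is real stable, $b+c\in\Ab_h$, and $\Phi^i_h(b+c)\le\Phi^i_g(b)$. So the inductive hypothesis also applies to $h$ and $b+c$ on $H$. It shows that the right side is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:master}]
Take $g=g_\mu$ and $b=\bone$. The coefficients of $g$ are nonnegative, so $b\in\Ab_g$. Also $\Phi^i_g(b)=p_i$. By Theorem~\ref{thm:barrier}, the point given by $Z=I+\sum_ip_iB_i$ and $w_i=1+\Tr B_i$ lies in $\Ab_{P[g_\mu]}$. Now apply Theorem~\ref{thm:round}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:master} to $B_i=tA_i$, with $t=1/\sqrt{\delta\eps}$. The resulting set satisfies $\frac{t}{1+t\eps}\sum_{i\in S}A_i\prec(1+t\delta)I$. Therefore
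$$\Big\|\sum_{i\in S}A_i\Big\|<\frac{(1+t\eps)(1+t\delta)}{t}=\big(\sqrt\delta+\sqrt\eps\big)^2.$$
In the setting of Theorem~\ref{thm:ao}, take $A_i=v_iv_i^*$, $\delta=\eps_1$ and $\eps=\eps_2$.
\end{proof}

\section{A Matching Lower Bound}

The example lives on a rooted tree, and is tested on a vector spread evenly over the levels, as in the Alon--Boppana bound. The expression in Theorem~\ref{thm:lower}(a) also appears in \cite{RL}, as an upper bound for paving.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
(a) For a large integer $n$, define $\sigma$ and $\tau$ by
$$\sigma+\tau=\eps_2,\qquad kn\sigma+\frac{k}{k-1}\tau=1.$$
As $n\to\infty$, we have $n\sigma\to\frac1k-\frac{\eps_2}{k-1}>0$ and $\tau\to\eps_2$. So $\sigma,\tau>0$ for large $n$.

Take a rooted tree of depth $L$ in which every node of depth less than $L$ has $n$ \emph{groups} of $k-1$ children. The coordinates of our space are indexed by the nodes. For a group $\gamma$, let $e_\gamma$ be the coordinate vector of its parent, and let $\Pi_\gamma$ be the projection onto the $k-1$ coordinates of its members. In the range of $\Pi_\gamma$, choose unit vectors $u_{\gamma,1},\dots,u_{\gamma,k}$ that form a regular simplex. Then $\sum_ju_{\gamma,j}=0$ and $\sum_ju_{\gamma,j}u_{\gamma,j}^*=\frac k{k-1}\Pi_\gamma$. The vectors
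$$v_{\gamma,j}=\sqrt\sigma\,e_\gamma+\sqrt\tau\,u_{\gamma,j}$$
have squared norm $\eps_2$, and
$$\sum_{\gamma,j}v_{\gamma,j}v_{\gamma,j}^*=\sum_\gamma\Big(k\sigma\,e_\gamma e_\gamma^*+\frac{k\tau}{k-1}\Pi_\gamma\Big)\preceq I.$$
This matrix is diagonal, so we can complete it to $I$ with short multiples of coordinate vectors. Let $\mu$ choose one index $j$ for each group, uniformly and independently, and never choose the added vectors. Then $\mu$ is homogeneous and strongly Rayleigh, with marginals at most $1/k$.

Fix any outcome, and write $u_\gamma$ and $v_\gamma$ for the vectors chosen in group $\gamma$. Let $x_0$ be the coordinate vector of the root, and for $0\le\ell<L$ put
$$x_{\ell+1}=\frac1{\sqrt n}\sum_\gamma\langle x_\ell,e_\gamma\rangle\,u_\gamma.$$
Each $x_\ell$ is a unit vector supported at depth $\ell$. So $x=\sum_{\ell=0}^Lx_\ell$ has $\norm x^2=L+1$. If the parent of $\gamma$ has depth $\ell$, then $\langle x,v_\gamma\rangle=(\sqrt\sigma+\sqrt{\tau/n})\langle x_\ell,e_\gamma\rangle$. Squaring and summing over all groups gives
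$$\Big\|\sum_\gamma v_\gamma v_\gamma^*\Big\|\ge\frac L{L+1}\big(\sqrt{n\sigma}+\sqrt\tau\big)^2.$$
Taking $n$ and $L$ large proves (a).

(b) For large $k$, apply (a) with $\eps_2=\eps/(k\delta)$, and put $A_i=k\delta\,v_iv_i^*$. Then $\Tr A_i\le\eps$ and $\sum_ip_iA_i\preceq\delta I$. The lower bound can be made arbitrarily close to $(\sqrt{\delta-\eps/(k-1)}+\sqrt\eps)^2$, which tends to $(\sqrt\delta+\sqrt\eps)^2$ as $k\to\infty$.
\end{proof}

\section{Discussion}

Theorems~\ref{thm:main} and~\ref{thm:lower} determine the optimal bound in terms of the expected sum and the traces. Isotropy and a bound on the marginals carry a little more information. When $\eps_1$ and $\eps_2$ are not small, we have not determined the exact optimum inside the window \eqref{eq:window}.

The statement of Theorem~\ref{thm:master} depends on $\mu$ only through its support and its marginals. It is natural to ask whether the same inequality, with $\preceq$, holds for every matroid and every point of its base polytope. Our proof does not reach this case, because it uses real stability in Lemmas~\ref{lem:shift} and~\ref{lem:derivative} and in Theorem~\ref{thm:round}. The proof also gives no efficient way to find the set $S$.

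\end{document}
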